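\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Slab}{\mathbb{S}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Bl}{\mathcal{B}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[On the percolation threshold of slabs]{On the percolation threshold of slabs\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

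\begin{abstract}
We prove the finite-size shift law for bond percolation on $\Z^3$: at the percolation threshold of the slab of thickness $n$, the correlation length of the full lattice is comparable to $n$. Consequently, the shift exponent exists if and only if the supercritical correlation length exponent $\nu$ exists, and it is then equal to $1/\nu$.

The argument has two halves, which treat the scales below and above a finite-size length. The second half rests on a local uniqueness estimate at the scale of the correlation length, uniform as $p\downarrow p_c$, which needs no sprinkling.

As a by-product, we determine the scaling form of the volume tail of finite clusters in the slightly supercritical phase.
\end{abstract}

\maketitle

\section{Introduction and main results}

A central prediction of the finite-size scaling theory of Fisher and Barber \cite{FB72} is that a film of thickness $n$ becomes critical when the correlation length of the unconfined system is of order $n$. If this length diverges with exponent $\nu$, the critical point of the film should therefore be shifted by about $n^{-1/\nu}$. For percolation, this \emph{shift law} is used to interpret experiments and simulations on thin layers, see \cite{CGAG80,SL03}. Its qualitative counterpart, the convergence of slab thresholds to the bulk threshold, is the theorem of Grimmett and Marstrand \cite{GM90}.

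Critical percolation in three dimensions has recently become much better understood. The threshold of a slab, however, lies strictly above $p_c$, and the classical supercritical arguments have constants that degenerate as $p\downarrow p_c$. In this paper we construct a renormalisation that works at a fixed multiple of the correlation length, however close $p$ is to $p_c$, and we use it to prove the shift law on $\Z^3$.

\subsection{Background}
Slab thresholds converge to $p_c$ by \cite{GM90}, they are strictly larger than $p_c$ by \cite{AG91}, and there is no infinite cluster at the threshold of a slab by \cite{DST16}. Percolation in a slab implies that the correlation length is finite \cite{CCN87}, and it is the starting point of the coarse graining of Pisztora \cite{Pis96}. The proof in \cite{GM90} was made quantitative in \cite{DKT21}, where the shift was bounded by $C/\sqrt{\log n}$. None of these arguments compares the thickness with the correlation length, because they connect clusters at individual sites or by sprinkling.

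In the plane, the near-critical theory is due to Kesten \cite{Kes87}. In higher dimensions, parts of it were derived from scaling postulates in \cite{BCKS99,BCKS01}. The absence of an infinite cluster at $p_c$ on $\Z^3$ was reduced to a connection inequality in \cite{KN24} and was proved this year, see \cite{OAI26}. Feng \cite{Fen26} then obtained polynomial decay of the one-arm probability from an inequality which compares a conditioned cluster with deterministic paths. Guo, Li and Zeng \cite{GLZ26} used that inequality to prove quasi-multiplicativity and hyperscaling at $p_c$ on $\Z^3$. These last two preprints are the works closest to ours, and we use one theorem from each.

As far as we know, the shift law has not been proved before on $\Z^3$, even at the level of exponents and under the assumption that they exist.

\subsection{Main results}
We begin with some notation. Let $\Prob_p$ be Bernoulli bond percolation on $\Z^3$, with critical point $p_c$. We write $\Cl$ for the cluster of the origin and $\theta(p):=\Prob_p(|\Cl|=\infty)$. Distances and diameters are taken in the maximum norm $|\cdot|$, and
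\[
B_n(x):=\{y\in\Z^3: |y-x|\le n\},\qquad \partial B_n(x):=\{y\in\Z^3:|y-x|=n\},\qquad B_n:=B_n(0).
\]
We say that $X\con Y$ in $U$ if an open path with vertices in $U$, possibly of length zero, joins $X$ to $Y$. The slab of thickness $n$ is $\Slab_n:=\Z^2\times\{1,\dots,n\}$, and $p_c(\Slab_n)$ is its critical point. For $p\in(p_c,1)$, the \emph{correlation length} is given by
\[
\frac1{\xi(p)}:=\lim_{n\to\infty}-\frac1n\log\Prob_p\big(0\con\partial B_n,\ |\Cl|<\infty\big).
\]
The limit exists and lies in $(0,\infty)$, see \cite[Theorems 8.18 and 8.21]{Gri99}.

Our main result is the following.

\begin{thm}\label{thm:main}
There exist $p_0>p_c$ and $C>1$ such that, for all $p\in(p_c,p_0]$ and $n\ge1$,
\[
p<p_c(\Slab_n)\quad\text{if } n\le C^{-1}\xi(p),\qquad\text{and}\qquad p>p_c(\Slab_n)\quad\text{if } n\ge C\xi(p).
\]
Moreover, for all $n\ge1$,
\begin{equation}\label{eq:shift}
C^{-1}n\le\xi\big(p_c(\Slab_n)\big)\le Cn.
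\end{equation}
\end{thm}

Theorem \ref{thm:main} does not assume that any critical exponent exists. In terms of exponents it reads as follows.

\begin{cor}\label{cor:exp}
Let $\nu\in(0,\infty)$. Then $\xi(p)=(p-p_c)^{-\nu+o(1)}$ as $p\downarrow p_c$ if and only if $p_c(\Slab_n)-p_c=n^{-1/\nu+o(1)}$ as $n\to\infty$.

In any case, there exist $b,c,C>0$ such that
\begin{equation}\label{eq:poly}
cn^{-3/2}\le p_c(\Slab_n)-p_c\le Cn^{-b}\qquad\text{for all } n\ge1.
\end{equation}
\end{cor}

The upper bound in \eqref{eq:poly} improves the rate of \cite{DKT21} in dimension three, and the lower bound comes from the argument of \cite{CCFS86}. We stress that the existence of $\nu$ remains open, and that we do not compare $\xi$ with the subcritical correlation length. Our proof is also specific to three dimensions, where the critical cluster is large enough to hit any long path.

Both the thickness and the correlation length will be compared with a third length.

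\begin{defn}\label{def:L}
Let $W_p(m,n):=\Prob_p(B_m\con\partial B_n)$. Given $\varepsilon\in(0,1/4)$, an integer $K\ge2$ and $p\in(p_c,1)$, we set
\[
L(p):=\min\big\{n\ge1: W_p(n,Kn)\ge1-\varepsilon\big\}.
\]
\end{defn}

This length is finite because $\Prob_p(B_n\con\infty)\to1$ as $n\to\infty$. We divide Theorem \ref{thm:main} into a statement about thin slabs and a statement about thick slabs.

\begin{thm}\label{thm:thin}
Let $\varepsilon\in(0,1/4)$ and $K\ge2$. Suppose that $p\in(p_c,1)$ and $L(p)\ge2$.

Then there exists $c>0$, depending only on $\varepsilon$ and $K$, such that $p<p_c(\Slab_n)$ for all $n\le cL(p)$. Moreover, $\xi(p)\ge cL(p)$.
\end{thm}

\begin{thm}\label{thm:thick}
One can choose $\varepsilon\in(0,1/4)$, an arbitrarily large $K$, and $C>0$ in such a way that, for every $p\in(p_c,1)$, we have $p>p_c(\Slab_n)$ for all $n\ge CL(p)$. Moreover, $\xi(p)\le CL(p)$.
\end{thm}

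Theorem \ref{thm:thin} follows by stacking slabs inside an annulus and by enclosing a tube in a closed surface. The main work lies in Theorem \ref{thm:thick}, which we deduce from a local uniqueness estimate (Proposition \ref{prop:good}). To prove it, we show that two clusters crossing a thin shell merge in it with probability bounded below, whatever has been revealed inside. There are polynomially many pairs of crossing clusters, in units of $L(p)$, while the chance that a given pair stays apart is exponentially small in the number of shells.

The same coarse graining describes large finite clusters. For fixed $p>p_c$, the logarithm of $\Prob_p(k\le|\Cl|<\infty)$ is of order $-k^{2/3}$, see \cite{ADS80,KZ90,Cer00}. We identify the dependence on $p$, uniformly near $p_c$.

\begin{thm}\label{thm:volume}
Let $p_0$ be as in Theorem \ref{thm:main} and let $V(p):=\theta(p)\xi(p)^3$.

Then there exist $c,C>0$ such that, for all $p\in(p_c,p_0]$ and $k\ge V(p)$,
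\[
c\,\theta(p)\,e^{-C(k/V(p))^{2/3}}\le\Prob_p\big(k\le|\Cl|<\infty\big)\le C\,\theta(p)\,e^{-c(k/V(p))^{2/3}}.
\]
\end{thm}

\subsection{Organisation of paper}
Section \ref{sec:paths} states the two results that we take from \cite{Fen26,GLZ26} and derives estimates for connecting long paths. Theorem \ref{thm:thin} is proved in Section \ref{sec:thin} and Theorem \ref{thm:thick} in Section \ref{sec:thick}. We combine them in Section \ref{sec:main}. Appendix \ref{app:volume} contains the proof of Theorem \ref{thm:volume}.

\section{Connections between long paths}\label{sec:paths}

The aim of this section is to show that two deterministic paths are connected with probability bounded below, even when the connection is confined to a prescribed region. A path is a lattice path, identified with its set of vertices; it need not be open unless we say so. We use the Harris and BK inequalities \cite[Chapter 2]{Gri99} freely. Constants $c,C$ may change from line to line and never depend on $p$ or on the scales.

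For real $t\ge0$, let $\pi_p(t):=\Prob_p(0\con\partial B_{\lfloor t\rfloor})$ and $\pi:=\pi_{p_c}$. Our first input is \cite[Theorem 2]{Fen26}, in the form given in \cite[(2.9)]{GLZ26}.

\begin{thm}[Feng]\label{thm:feng}
Consider independent bond percolation on a finite graph, with arbitrary edge parameters in $[0,1]$. Let $A$ and $T$ be sets of vertices and let $o\notin A$ satisfy $\Prob(o\con A)>0$. Suppose that $\Prob(\gamma\con T)\ge\rho$ for every simple path $\gamma$ from $o$ to $A$.

Then $\Prob(o\con T\mid o\con A)\ge1-(1-\rho)^{1/3}\ge\rho/3$.
\end{thm}

The second input is part of \cite[Theorem 1.1]{GLZ26}, whose proof uses an annulus estimate from a companion paper by the same authors.

\begin{thm}[Guo, Li and Zeng]\label{thm:glz}
There exist $0<\kappa\le a<1$ and an integer $K_0\ge1$ such that, for all $1\le m\le n$ and $x\in\Z^3\setminus\{0\}$,
\begin{gather}
c\Big(\frac mn\Big)^a\le c'\,\frac{\pi(n)}{\pi(m)}\le W_{p_c}(m,n)\le C'\,\frac{\pi(n)}{\pi(m)}\le C\Big(\frac mn\Big)^\kappa,\label{eq:qm}\\
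\Prob_{p_c}\big(0\con x\text{ in }B_{K_0|x|}\big)\ge c\,\pi(|x|)^2,\label{eq:two}
\end{gather}
for some constants $c,c',C,C'>0$.
\end{thm}

We will apply Theorem \ref{thm:feng} with a set in place of $o$.

\begin{lem}\label{lem:feng}
In the setting of Theorem \ref{thm:feng}, let $X$, $A$ and $T$ be sets of vertices. Suppose that $\Prob(X\cup\gamma\con T)\ge\rho$ for every simple path $\gamma$ from $X$ to $A$.

Then
\begin{align}
\Prob(X\con A,\ X\ncon T)&\le(1-\rho)^{1/3}\,\Prob(X\con A),\label{eq:F1}\\
\Prob(X\con T)&\ge\tfrac{\rho}{3}\,\Prob(X\con A).\label{eq:F2}
\end{align}
\end{lem}

\begin{proof}
Join a new vertex $o$ to each vertex of $X$ by an edge of parameter one. A simple path from $o$ to $A$ consists of $o$ followed by a path $\gamma$ from $X$ to $A$. It is connected to $T$ in the new graph exactly when $X\cup\gamma\con T$ in the old one. Now apply Theorem \ref{thm:feng}.
\end{proof}

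Call a subset of $\Z^3$ \emph{$r$-long} if it is connected and has diameter at least $2r$. The next lemma is a two-path version of the hitting estimate in \cite[Section 2]{GLZ26}, and it is here that $a<1$ matters. We set $K_1:=8K_0+4$.

\begin{lem}\label{lem:two}
There exists $c_1\in(0,1)$ with the following property. If $p\ge p_c$, $r\ge1$, and $S,S'$ are $r$-long sets that meet $B_{3r}$, then
\[
\Prob_p\big(S\con S'\text{ in }B_{K_1r}\big)\ge c_1.
\]
\end{lem}

\begin{proof}
We may take $p=p_c$. If $r<10$ it suffices to open a path of at most $18r$ edges, so let $r\ge10$ and $m:=\lfloor r/10\rfloor$.

Pick $u\in S\cap B_{3r}$. The set $S'$ contains two points of $B_{4r}$ at distance $r$ from each other, and one of them, say $v$, satisfies $|v-u|\ge r/2\ge5m$. For $1\le i\le m$, choose $u_i\in S$ and $v_i\in S'$ with $|u_i-u|=|v_i-v|=i$. Then $3m\le|u_i-v_j|\le8r$. Let $N$ be the number of pairs $(i,j)$ such that $u_i\con v_j$ in $B_{K_1r}$. By \eqref{eq:qm} and \eqref{eq:two},
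\begin{equation}\label{eq:first}
\E N\ge cm^2\pi(m)^2.
\end{equation}

Let $N_u$ be the number of indices $i$ with $u_i\con\partial B_m(u_i)$, and define $N_v$ likewise. Then $N\le N_uN_v$. The two factors are independent, since they depend on the disjoint boxes $B_{2m}(u)$ and $B_{2m}(v)$.

Fix $i,i'$ and let $d:=|u_i-u_{i'}|$, so that $|i-i'|\le d\le2m$. We claim that both indices are counted by $N_u$ with probability at most $C\pi(d)\pi(m)$. This is clear if $d=0$. Otherwise, the two points have arms of length $\lfloor d/3\rfloor$ in disjoint boxes contained in $B_{2d}(u_i)$. If $d\le m/2$, there is in addition an independent crossing from $B_{2d}(u_i)$ to $\partial B_m(u_i)$. The probability is thus at most $\pi(d/3)^2W_{p_c}(2d,m)$ if $d\le m/2$, and at most $\pi(d/3)^2$ if $d>m/2$. In both cases the claim follows from \eqref{eq:qm}.

Summing, and using \eqref{eq:qm} with $a<1$, we find
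\[
\E N_u^2\le Cm\,\pi(m)\sum_{k=0}^m\pi(k)\le Cm^2\pi(m)^2.
\]
The same holds for $N_v$, so $\E N^2\le Cm^4\pi(m)^4$. Together with \eqref{eq:first} and the Cauchy--Schwarz inequality, this gives $\Prob_{p_c}(N>0)\ge c$.
\end{proof}

We now propagate this estimate along a chain of boxes. Define
\begin{equation}\label{eq:sigma}
\rho_p(r):=\inf_S\Prob_p\big(S\con B_r(re_1)\text{ in }B_{K_1r}\big),\qquad \sigma_p(r):=1-\big(1-\rho_p(r)\big)^{1/3},
\end{equation}
where the infimum is over $r$-long sets $S$ that meet $B_r$. Since $B_r(re_1)$ is itself $r$-long, Lemma \ref{lem:two} gives
\begin{equation}\label{eq:sigmalow}
\sigma_p(r)\ge c_1/3\qquad\text{for all } p\ge p_c\text{ and } r\ge1.
\end{equation}

\begin{lem}\label{lem:chain}
Let $p\ge p_c$, let $z_0,\dots,z_k$ be a nearest-neighbour path in $r\Z^3$, and let $U:=\bigcup_iB_{K_1r}(z_i)$. Suppose that $S$ and $S'$ are $r$-long sets that meet $B_r(z_0)$ and $B_r(z_k)$, respectively.

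Then
\[
\Prob_p\big(S\con B_r(z_k)\text{ in }U\big)\ge\sigma_p(r)^k\qquad\text{and}\qquad\Prob_p\big(S\con S'\text{ in }U\big)\ge\frac{c_1}3\,\sigma_p(r)^k.
\]
\end{lem}

\begin{proof}
We work in the graph induced on $U$, with $X:=S\cap U$. If $\gamma$ is a path from $X$ to $B_r(z_i)$, then $S\cup\gamma$ is $r$-long and meets $B_r(z_i)$. By \eqref{eq:sigma} and the lattice symmetries, $X\cup\gamma$ is connected to $B_r(z_{i+1})$ with probability at least $\rho_p(r)$. Hence, by \eqref{eq:F1},
\[
\Prob_p\big(X\con B_r(z_{i+1})\big)\ge\sigma_p(r)\,\Prob_p\big(X\con B_r(z_i)\big).
\]
As $X$ meets $B_r(z_0)$, the first bound follows by induction. For the second, apply \eqref{eq:F2} with $A=B_r(z_k)$ and $T=S'\cap U$, taking $\rho=c_1$ from Lemma \ref{lem:two}.
\end{proof}

\begin{cor}\label{cor:shell}
Let $p\ge p_c$, let $1\le m<n$, and let $\gamma,\gamma'$ be paths from $B_m$ to $\partial B_n$. If $n-m\ge3K_1r$ for an integer $r\ge1$, then
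\begin{equation}\label{eq:shell}
\Prob_p\big(\gamma\con\gamma'\text{ in }B_n\setminus B_m\big)\ge\frac{c_1}3\,\sigma_p(r)^{10n/r}.
\end{equation}
Moreover, there is an absolute constant $c_2\in(0,1)$ such that this probability is at least $c_2$ whenever $n=2m$.
\end{cor}

\begin{proof}
Choose a multiple $s$ of $r$ with $m+K_1r<s\le n-K_1r$. For $z\in r\Z^3\cap\partial B_s$, the box $B_{K_1r}(z)$ lies in $B_n\setminus B_m$. Each of the two paths is $r$-long and passes within distance $r$ of such a point $z$. Any two of these points are joined in $r\Z^3\cap\partial B_s$ by a nearest-neighbour path with at most $10s/r$ steps. So \eqref{eq:shell} follows from Lemma \ref{lem:chain}.

If $n=2m$ and $m\ge3K_1$, take $r=\lfloor m/(3K_1)\rfloor$ and use \eqref{eq:sigmalow}. If $m<3K_1$, open a path of bounded length in $\partial B_{2m}$.
\end{proof}

\section{Thin slabs and proof of Theorem \ref{thm:thin}}\label{sec:thin}

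Throughout this section, constants may depend on $\varepsilon$ and $K$. We put $m:=L(p)-1$. Then $m\ge L(p)/2$ and, by Definition \ref{def:L},
\begin{equation}\label{eq:block}
\Prob_p(B_m\ncon\partial B_{Km})>\varepsilon.
\end{equation}
The two assertions of Theorem \ref{thm:thin} are Propositions \ref{prop:noperc} and \ref{prop:xilow}.

\subsection{Absence of percolation}

\begin{prop}\label{prop:noperc}
There exists $c>0$ such that $p<p_c(\Slab_n)$ for all $n\le cm$.
\end{prop}

\begin{proof}
Let $n\le m$. Call $v\in m\Z^2$ \emph{occupied} if an open path in $\Slab_n$ joins the column $(v+[-m,m]^2)\times\{1,\dots,n\}$ to a vertex at horizontal distance $Km$ from $v$. Let $q$ be the probability of this event.

At least $m/n$ disjoint translates of $\Slab_n$ fit between the heights $-m$ and $m$. If the origin is occupied in any one of them, then $B_m\con\partial B_{Km}$. By independence and \eqref{eq:block}, we have $\varepsilon\le(1-q)^{m/n}$, whence $q\le(n/m)\log(1/\varepsilon)$. So, if $n\le cm$ with $c$ small,
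\begin{equation}\label{eq:q}
q<4^{-(4K+1)^2}.
\end{equation}

An infinite open path in $\Slab_n$ produces an infinite self-avoiding path of occupied sites in $m\Z^2$. There are at most $4^k$ self-avoiding paths with $k$ sites starting from a given site. Each contains at least $k/(4K+1)^2$ sites at mutual distance greater than $2Km$, whose states are independent. Hence \eqref{eq:q} rules out percolation in $\Slab_n$. Since $q$ is continuous in $p$, the same is true for slightly larger parameters, and so $p<p_c(\Slab_n)$.
\end{proof}

\subsection{The lower bound on the correlation length}

\begin{prop}\label{prop:xilow}
There exists $c>0$ such that $\xi(p)\ge cm$.
\end{prop}

The proof needs a bound on the cost of cutting a box off from infinity.

\begin{lem}\label{lem:cut}
Let $D\subset\Z^3$ be a rectangular box with side lengths $s_1,s_2,s_3\ge m$.

Then there is an event, depending only on edges with both endpoints outside $D$, which implies $D\ncon\infty$ and has probability at least $\exp\big(-C(s_1s_2+s_2s_3+s_1s_3)/m^2\big)$.
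\end{lem}

\begin{proof}
Let $\Sigma$ be the set of vertices at distance $Km+1$ from $D$. Cover it by at most $C(s_1s_2+s_2s_3+s_1s_3)/m^2$ boxes $B_m(z)$ with $z\in\Sigma$, and require that $B_m(z)\ncon\partial B_{Km}(z)$ for each of them. Then no infinite open path meets $\Sigma$. The events are decreasing, so the bound follows from \eqref{eq:block} and the Harris inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:xilow}]
Let $k\ge2$, let $S$ be the segment from $0$ to $-2me_1$, and let $D:=\bigcup_{i=0}^kB_{K_1m}(ime_1)$. By Lemma \ref{lem:chain}, \eqref{eq:sigmalow} and the Harris inequality, with probability at least $p^{2m}(c_1/3)^k$ the segment $S$ is open and connected to $B_m(kme_1)$ in $D$. This event is independent of the one in Lemma \ref{lem:cut}. Therefore
\[
\Prob_p\big(0\con\partial B_{(k-1)m},\ |\Cl|<\infty\big)\ge p^{2m}e^{-Ck}.
\]
Letting $k\to\infty$, we obtain $1/\xi(p)\le C/m$.
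\end{proof}

\section{Thick slabs and proof of Theorem \ref{thm:thick}}\label{sec:thick}

We first prove local uniqueness at a scale proportional to $L(p)$, and then deduce Theorem \ref{thm:thick} by coarse graining. Given a small $\varepsilon>0$ and the constant $c_2$ of Corollary \ref{cor:shell}, we set
\begin{equation}\label{eq:param}
J:=\Big\lceil\frac{\log\varepsilon}{\log(1-c_2)}\Big\rceil,\qquad K:=2^J,\qquad\delta:=2\varepsilon^{1/72},\qquad M:=\lfloor\delta^{-1/2}\rfloor.
\end{equation}
Thus $(1-c_2)^J\le\varepsilon$ and $K\le2\varepsilon^{-C}$. Also $K\to\infty$ as $\varepsilon\to0$. For $p\in(p_c,1)$, write
\[
L:=L(p),\qquad r:=KL,\qquad R:=Mr.
\]

\subsection{Local uniqueness}
In this subsection, constants do not depend on $\varepsilon$. We call a site $v\in R\Z^3$ \emph{good} if the following two conditions hold, and \emph{bad} otherwise:
\begin{enumerate}[(a)]
\item $B_R(w)\con\partial B_{5R}(v)$ for each of the $27$ sites $w\in R\Z^3$ with $|w-v|\le R$;
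\item at most one cluster of the configuration restricted to $B_{4R}(v)$ joins $B_{2R}(v)$ to $\partial B_{4R}(v)$.
\end{enumerate}

\begin{prop}\label{prop:good}
Let $\eta>0$. If $\varepsilon$ is sufficiently small, depending only on $\eta$, then
\[
\Prob_p(0\text{ is good})\ge1-\eta\qquad\text{for all } p\in(p_c,1).
\]
\end{prop}

Three lemmata precede the proof. The first shows that the steps in Lemma \ref{lem:chain} succeed with high probability at scale $r$. Steering by quarter-faces is a device from \cite{GM90}.

\begin{lem}\label{lem:step}
We have $\sigma_p(r)\ge1-\delta$.
\end{lem}

\begin{proof}
Let $S$ be an $r$-long set and let $u\in S\cap B_r$. Then $S$ contains a path $\gamma_0$ from $u$ to $\partial B_r(u)$ inside $B_r(u)$. All connections in this proof are in $B_r(u)$.

The set $\partial B_r(u)$ is the union of $24$ quarter-faces. Let $F$ be the one that lies in the plane $\{x_1=u_1+r\}$ and in which each of the other two coordinates moves from $u$ towards zero (either way if it is zero). Then $F\subset B_r(re_1)$. By symmetry, the Harris inequality and Definition \ref{def:L},
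\begin{equation}\label{eq:root}
\Prob_p\big(F\ncon B_L(u)\big)\le\big(1-W_p(L,KL)\big)^{1/24}\le\varepsilon^{1/24}.
\end{equation}

Let $\gamma$ be any path from $F$ to $B_L(u)$. Both $\gamma$ and $\gamma_0$ cross the $J$ disjoint shells $B_{2^{j+1}L}(u)\setminus B_{2^jL}(u)$, $0\le j<J$. By Corollary \ref{cor:shell} and independence, $\Prob_p(\gamma\ncon\gamma_0)\le(1-c_2)^J\le\varepsilon$. We may therefore apply \eqref{eq:F1} with $X=F$, $A=B_L(u)$ and $T=\gamma_0$, to get
\[
\Prob_p\big(F\con B_L(u),\ F\ncon\gamma_0\big)\le\varepsilon^{1/3}.
\]
With \eqref{eq:root}, this shows that $1-\rho_p(r)\le2\varepsilon^{1/24}$. The result follows from \eqref{eq:sigma}.
\end{proof}

From now on, $\varepsilon$ is so small that $M\ge2$ and $40M\delta\le1/2$. By Lemma \ref{lem:step} and \eqref{eq:shell}, if $n\le4R$ and $n-m\ge3K_1r$, then any two paths $\gamma,\gamma'$ from $B_m$ to $\partial B_n$ satisfy
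\begin{equation}\label{eq:thinshell}
\Prob_p\big(\gamma\con\gamma'\text{ in }B_n\setminus B_m\big)\ge c_1/6.
\end{equation}
The point is that \eqref{eq:thinshell} holds for shells that are much thinner than their radius.

\begin{lem}\label{lem:pair}
Fix the states of the edges in $B_{3R}$, and let $X,Y\subset B_{3R}$.

Then the conditional probability that $X\con\partial B_{4R}$, $Y\con\partial B_{4R}$ and $X\ncon Y$ in $B_{4R}$ is at most $(1-c_1/216)^{\lfloor M/(3K_1)\rfloor}$.
\end{lem}

\begin{proof}
For $0\le j\le M/(3K_1)$, let $n_j:=3R+3K_1rj\le4R$. Let $E_j$ be the event that $X\con\partial B_{n_j}$, $Y\con\partial B_{n_j}$ and $X\ncon Y$, all in $B_{n_j}$. These events decrease with $j$, and each contains the event in the statement. It is enough to show that $E_{j+1}$ has probability at most $1-c_1/216$ given the edges in $B_{n_j}$.

The conditional law $\Prob$ is an independent percolation on $B_{n_{j+1}}$ in which the revealed edges have parameter $0$ or $1$. Put $A:=\partial B_{n_{j+1}}$, $\alpha:=\Prob(X\con A)$ and $\beta:=\Prob(Y\con A)$. Let $\gamma$ be a path from $X$ to $A$. By \eqref{eq:thinshell}, which involves only unrevealed edges, every path from $Y$ to $A$ is connected to $\gamma$ with probability at least $c_1/6$. So \eqref{eq:F2}, with source $Y$ and target $\gamma$, gives
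\[
\Prob(Y\con\gamma)\ge c_1\beta/18.
\]
This holds for every $\gamma$. A second application of \eqref{eq:F2}, with source $X$ and target $Y$, gives $\Prob(X\con Y)\ge c_1\alpha\beta/54$. Consequently,
\[
\Prob(E_{j+1})\le\min\big\{\alpha,\ \beta,\ 1-c_1\alpha\beta/54\big\}\le1-c_1/216,
\]
where we distinguished whether or not $\alpha$ and $\beta$ are both at least $1/2$.
\end{proof}

The last lemma uses the minimality of $L$.

\begin{lem}\label{lem:count}
Let $N$ be the number of clusters of the configuration restricted to $B_{3R}$ that join $B_{2R}$ to $\partial B_{3R}$. Then $\E_pN^2\le C(MK)^4\varepsilon^{-2}$.
\end{lem}

\begin{proof}
If $L=1$, then $N\le|\partial B_{2R}|\le C(MK)^2$. Otherwise, let $m:=L-1$ and cover $\partial B_{2R}$ by at most $C(MK)^2$ boxes $B_m(z)$. Let $N_z$ be the maximal number of edge-disjoint open paths from $B_m(z)$ to $\partial B_{Km}(z)$. Since $R\ge(K+1)m$, every cluster counted by $N$ contains such a path for some $z$, and so $N\le\sum_zN_z$. By \eqref{eq:block} and the BK inequality, $\Prob_p(N_z\ge k)\le(1-\varepsilon)^k$, which gives $\E_pN_z^2\le2\varepsilon^{-2}$. We conclude by the triangle inequality in $L^2$.
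\end{proof}

We can now establish local uniqueness.

\begin{proof}[Proof of Proposition \ref{prop:good}]
Fix $w\in R\Z^3$ with $|w|\le R$. Apply Lemma \ref{lem:chain} to $S=B_r(w)$ and the straight path of $7M$ steps from $w$ to $w+7Re_1$. By Lemma \ref{lem:step}, $B_R(w)\con\partial B_{5R}$ with probability at least $1-7M\delta$. So (a) fails with probability at most $189\,\delta^{1/2}$.

If (b) fails, then two of the clusters counted in Lemma \ref{lem:count} are connected to $\partial B_{4R}$, but not to each other, in $B_{4R}$. Condition on the edges in $B_{3R}$ and apply Lemma \ref{lem:pair} to each pair of these clusters. It follows that (b) fails with probability at most
\[
C(MK)^4\varepsilon^{-2}\,(1-c_1/216)^{\lfloor M/(3K_1)\rfloor}.
\]
By \eqref{eq:param}, the prefactor is at most a power of $1/\varepsilon$, while $M\ge c\varepsilon^{-1/144}$. Both failure probabilities therefore tend to zero with $\varepsilon$, uniformly in $p$.
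\end{proof}

\subsection{Coarse graining}
What remains is a static renormalisation of the kind used in \cite{Pis96}. If $v$ is good, exactly one cluster $\mathcal K_v$ of the configuration in $B_{4R}(v)$ joins $B_{2R}(v)$ to $\partial B_{4R}(v)$. It has the following properties.
\begin{enumerate}[(P1)]
\item $\mathcal K_v$ meets $B_R(w)$ for all $w\in R\Z^3$ with $|w-v|\le R$.
\item If $w$ is a good neighbour of $v$, then $\mathcal K_v\cap\mathcal K_w\ne\varnothing$.
\item Every cluster of diameter greater than $8R$ that meets $B_{2R}(v)$ contains $\mathcal K_v$.
\end{enumerate}
Indeed, the path from $B_R(w)$ to $\partial B_{5R}(v)$ given by (a) starts in $B_{2R}(v)\cap B_{2R}(w)$ and reaches both $\partial B_{4R}(v)$ and $\partial B_{4R}(w)$. This gives (P1) and (P2), and (P3) follows from (b).

For a finite connected set $\Bl\subset R\Z^3$, let $\partial\Bl$ be the set of sites of $\Bl$ adjacent to the infinite component of its complement. This set is connected when diagonal steps are allowed, see \cite[Lemma 2.1]{DP96}. Each coordinate line that meets $\Bl$ meets $\partial\Bl$, so the Loomis--Whitney inequality and the connectedness of $\Bl$ give
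\begin{equation}\label{eq:iso}
|\partial\Bl|\ge\max\big\{|\Bl|^{2/3},\ 1+\diam(\Bl)/R\big\}.
\end{equation}
In particular, for $\Bl\ni0$ there are at most $C^k$ possible sets $\partial\Bl$ of size $k$.

The state of $v$ depends only on the edges in $B_{5R}(v)$. By \cite{LSS97}, if each site is good with probability close enough to one, the good sites dominate an independent site percolation of density as close to one as we wish. By the Peierls argument, there is then an absolute constant $\eta>0$ such that the following hold whenever each site is good with probability at least $1-2\eta$.
\begin{enumerate}[(Q1)]
\item With probability at least $1/2$, the origin lies on an infinite path of good sites in $R\Z^2\times\{0\}$.
\item Any two given sites of a cube in $R\Z^3$ are joined by a path of good sites in that cube with probability at least $1/2$.
\item For $k>0$, with probability at least $1-e^{-k}$ there is no finite connected set $\Bl\ni0$ such that $|\partial\Bl|\ge k$ and all sites of $\partial\Bl$ are bad.
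\end{enumerate}

We now fix $\varepsilon$ so that Proposition \ref{prop:good} holds with this $\eta$. We may take $\varepsilon$ as small, and hence $K$ as large, as we like. Then $R=MKL(p)$ is a fixed multiple of $L(p)$.

\begin{proof}[Proof of Theorem \ref{thm:thick}]
By (Q1) and (P2), with positive probability there is an infinite open path in $\{|x_3|\le4R\}$. The probability of being good, with $R$ held fixed, is continuous in the parameter, so the same is true slightly below $p$. Hence $p>p_c(\Slab_n)$ for all $n\ge8R+1$.

For a finite cluster $\mathcal D$, let $\Bl(\mathcal D)$ be the set of $v\in R\Z^3$ such that $B_R(v)$ meets $\mathcal D$. This set is finite and connected. Suppose that $\diam\mathcal D>8R$. If $v\in\Bl(\mathcal D)$ is good, then all its neighbours belong to $\Bl(\mathcal D)$, by (P3) and (P1). Thus
\begin{equation}\label{eq:bad}
\text{all sites of }\partial\Bl(\mathcal D)\text{ are bad.}
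\end{equation}
If $\Cl$ is finite and reaches $\partial B_n$ with $n>8R$, then $|\partial\Bl(\Cl)|\ge n/R$ by \eqref{eq:iso}. By \eqref{eq:bad} and (Q3), this has probability at most $e^{-n/R}$. Hence $\xi(p)\le R$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

It remains to put the two halves together. We keep $\varepsilon$ and $K$ from Section \ref{sec:thick}. By \eqref{eq:qm}, we may assume that $K$ is so large that
\begin{equation}\label{eq:half}
W_{p_c}(n,Kn)\le1/2\qquad\text{for all } n\ge1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:half} and the continuity of $W_p(n,Kn)$ in $p$, we have $L(p)\to\infty$ as $p\downarrow p_c$. Choose $p_0\in(p_c,1)$ such that $L(p)\ge2$ on $(p_c,p_0]$. On this interval, Theorems \ref{thm:thin} and \ref{thm:thick} give
\begin{equation}\label{eq:equiv}
cL(p)\le\xi(p)\le CL(p),
\end{equation}
and the first assertion follows from the same two theorems.

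Since $\xi(p)\to\infty$ as $p\downarrow p_c$, that assertion shows that $p_c(\Slab_n)>p_c$ for all $n$ and that $p_c(\Slab_n)\downarrow p_c$. For large $n$ we may apply it with $p=p_c(\Slab_n)$. Neither strict inequality holds there, which gives \eqref{eq:shift}. The remaining finitely many $n$ are covered by increasing $C$, as $p_c<p_c(\Slab_n)<1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
If $\xi(p)=(p-p_c)^{-\nu+o(1)}$, the asymptotics of the shift follow from \eqref{eq:shift}. Conversely, for $p$ close to $p_c$, Theorem \ref{thm:main} gives
\[
p_c\big(\Slab_{\lceil C\xi(p)\rceil}\big)<p<p_c\big(\Slab_{\lfloor\xi(p)/C\rfloor}\big).
\]
So, if the shift is $n^{-1/\nu+o(1)}$, then $p-p_c=\xi(p)^{-1/\nu+o(1)}$.

For \eqref{eq:poly}, let $n$ be large and $p:=p_c(\Slab_n)$. By \eqref{eq:shift} and \eqref{eq:equiv}, $L:=L(p)$ is comparable to $n$. The events $\{B_{K^j}\con\partial B_{K^{j+1}}\}$ are independent, and those with $K^j<L$ have probability less than $1-\varepsilon$. Therefore $\theta(p)\le(1-\varepsilon)^{\log L/\log K}=L^{-b}$ with $b>0$. The upper bound follows from the mean-field inequality $\theta(p)\ge c(p-p_c)$, see \cite{DT16}.

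By the Cauchy--Schwarz inequality, the probability of an event depending on $N$ edges has derivative at most $\sqrt{N/(p(1-p))}$ in $p$. Hence, by Definition \ref{def:L} and \eqref{eq:half},
\[
\tfrac14\le W_p(L,KL)-W_{p_c}(L,KL)\le C(p-p_c)L^{3/2},
\]
which is the lower bound.
\end{proof}

\appendix

\section{The volume of finite clusters}\label{app:volume}

In this appendix we prove Theorem \ref{thm:volume}. Let $p\in(p_c,p_0]$, let $\theta:=\theta(p)$, and let $R$ be as in Section \ref{sec:thick}. By \eqref{eq:equiv}, $V_R:=\theta R^3$ is comparable to $V(p)$.

We start with a gluing estimate. At $p_c$, an estimate of this kind is sketched in \cite{GLZ26}.

\begin{lem}\label{lem:glue}
Let $m\ge1$, let $U\supset B_{2m}(x)$ be finite, and let $X\subset U\setminus B_{2m-1}(x)$. Then
\[
\Prob_p(x\con X\text{ in }U)\ge c\,\pi_p(2m)\,\Prob_p\big(B_m(x)\con X\text{ in }U\big).
\]
\end{lem}

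\begin{proof}
Let $\gamma$ be a path from $x$ to $\partial B_{2m}(x)$. By Corollary \ref{cor:shell}, every path from $X$ to $B_m(x)$ is connected to $\gamma$ in $U$ with probability at least $c_2$. So \eqref{eq:F2} gives $\Prob_p(X\con\gamma)\ge(c_2/3)\Prob_p(X\con B_m(x))$, with connections in $U$. Apply \eqref{eq:F2} again, with source $x$, $A=\partial B_{2m}(x)$ and target $X$.
\end{proof}

Taking $U=B_N$ and $X=\partial B_N$, we obtain $\pi_p(N)\ge c\,\pi_p(2m)W_p(m,N)$ for $N\ge2m$. We use this twice. First, with $m=R$ and $N\to\infty$, it gives $\pi_p(2R)\le C\theta$, because $\Prob_p(B_R\con\infty)\ge1/2$ by (Q1), (P1) and (P2). Second, with $N=2R$ and \eqref{eq:qm}, it gives $\pi_p(2m)\le C\theta(R/m)^a$ for $1\le m\le R$. Therefore
\begin{equation}\label{eq:arm}
\pi_p(t)\le C\theta\Big(1+\frac R{1+t}\Big)^a\qquad\text{for all } t\ge0.
\end{equation}

For $v\in R\Z^3$, let $Y_v$ be the number of $x\in B_R(v)$ with $x\con\partial B_R(x)$. The following bounds use the moment method of \cite{BCKS99}.

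\begin{lem}\label{lem:mom}
For all integers $N\ge R$ and $j\ge1$,
\[
\E_p|\Cl\cap B_N|^j\le\theta\,(Cj\theta N^3)^j\qquad\text{and}\qquad\E_pY_0^j\le(CjV_R)^j.
\]
\end{lem}

\begin{proof}
For $j\ge2$ and $x_1,\dots,x_j\in B_{2N}$, let $d_i:=\min_{l\ne i}|x_i-x_l|$, and set
\[
\Sigma_j:=\sum_{x_1,\dots,x_j\in B_{2N}}\ \prod_{i=1}^j\pi_p(d_i/3).
\]
The boxes $B_{\lfloor d_i/3\rfloor}(x_i)$ have no edges in common. By independence and translation invariance, $|B_N|\,\E_p|\Cl\cap B_N|^{j-1}\le\Sigma_j$. Likewise, $\E_pY_0^j\le\Sigma_j$ when $N=R$. It thus suffices to prove that $\Sigma_j\le(Cj\theta N^3)^j$; the case $j=1$ for $Y_0$ then follows from the case $j=2$.

Let $f(i)$ be the smallest index $l\ne i$ that attains $d_i$. All cycles of $f$ have length two. By \eqref{eq:arm} and $2a<3$,
\[
\sum_{|y|\le4N}\pi_p(|y|/3)\le C\theta N^3\qquad\text{and}\qquad\sum_{|y|\le4N}\pi_p(|y|/3)^2\le C\theta^2N^3.
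\]
Fix $f$ and sum over the points, starting from the leaves. Each index outside the cycles contributes at most $C\theta N^3$, and each cycle at most $C(\theta N^3)^2$. There are at most $j^j$ maps $f$, so the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Put $t:=k/V_R$, so that $t\ge c$.

\emph{Upper bound.} By Lemma \ref{lem:mom}, for some $\lambda>0$,
\begin{equation}\label{eq:expmom}
\E_pe^{\lambda Y_0/V_R}\le2\qquad\text{and}\qquad\E_p\big(e^{\lambda|\Cl\cap B_{8R}|/V_R}-1\big)\le C\theta.
\end{equation}
By the second bound, the event that $|\Cl|\ge k$ and $\diam\Cl\le8R$ has probability at most $C\theta e^{-\lambda t}$.

Let $\mathcal E$ be the event that $B_R$ meets a finite cluster $\mathcal D$ with $|\mathcal D|\ge k$ and $\diam\mathcal D>8R$. For such a cluster, $\Bl:=\Bl(\mathcal D)$ contains $0$ and $\sum_{v\in\Bl}Y_v\ge k$. Let $\mu>0$ be a small constant. By \eqref{eq:iso}, \eqref{eq:bad} and (Q3), the case $|\Bl|\ge\mu t$ has probability at most $e^{-(\mu t)^{2/3}}$.

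For the other case, note that the variables $Y_v$ with $v$ in a given class modulo $5R$ are independent. By H\"older's inequality and \eqref{eq:expmom}, for any fixed set $\Bl$,
\[
\Prob_p\Big(\sum_{v\in\Bl}Y_v\ge k\Big)\le2^{|\Bl|}e^{-\lambda t/125}.
\]
There are at most $C^s$ connected sets of $s$ sites containing $0$. So, for $\mu$ small, the case $|\Bl|<\mu t$ has probability at most $Ce^{-ct}$. Altogether, $\Prob_p(\mathcal E)\le Ce^{-ct^{2/3}}$. By translation invariance and the Cauchy--Schwarz inequality,
\[
\Prob_p\big(k\le|\Cl|<\infty,\ \diam\Cl>8R\big)\le\frac{\E_p(Y_0\mathbf 1_{\mathcal E})}{|B_R|}\le C\theta\,\Prob_p(\mathcal E)^{1/2},
\]
which proves the upper bound.

\emph{Lower bound.} Let $N\ge12R$ be a multiple of $R$, and let $U:=B_{N+4R}$. Suppose that $6R\le|x|\le N$, and choose $v\in R\Z^3\cap B_N$ with $|v-x|\le R$. By (Q2), (P1) and (P2), $B_R\con B_R(v)$ in $U$ with probability at least $1/2$. Apply Lemma \ref{lem:glue} with $m=2R$, first at $x$ with $X=B_{2R}$, and then at $0$ with $X=\{x\}$. Since $\pi_p\ge\theta$, we obtain $\Prob_p(0\con x\text{ in }U)\ge c\theta^2$.

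Let $Z$ be the number of such $x$ that are connected to $0$ in $U$. By the last bound, \eqref{eq:arm} and Lemma \ref{lem:mom},
\[
\E_pZ\ge c\theta^2N^3,\qquad\Prob_p(Z>0)\le C\theta,\qquad\E_pZ^2\le C\theta^3N^6.
\]
For every $s>0$ we have $\E_pZ\le s\,\Prob_p(Z>0)+(\E_pZ^2)^{1/2}\Prob_p(Z>s)^{1/2}$. Taking $s=c_3\theta N^3$ with $c_3$ small, we deduce that $\Prob_p(Z>c_3\theta N^3)\ge c\theta$.

Now choose the smallest admissible $N$ with $c_3\theta N^3\ge k$. Then $N\le CRt^{1/3}$. By Lemma \ref{lem:cut} with $D=U$, an event independent of $Z$, of probability at least $e^{-Ct^{2/3}}$, ensures that $\Cl$ is finite. This proves the lower bound.
\end{proof}

\begin{thebibliography}{CGAG80}

\bibitem[ADS80]{ADS80} M. Aizenman, F. Delyon and B. Souillard, \emph{Lower bounds on the cluster size distribution}, J. Stat. Phys. 23 (1980), 267--280.

\bibitem[AG91]{AG91} M. Aizenman and G. Grimmett, \emph{Strict monotonicity for critical points in percolation and ferromagnetic models}, J. Stat. Phys. 63 (1991), 817--835.

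\bibitem[BCKS99]{BCKS99} C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, \emph{Uniform boundedness of critical crossing probabilities implies hyperscaling}, Random Structures Algorithms 15 (1999), 368--413.

\bibitem[BCKS01]{BCKS01} C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, \emph{The birth of the infinite cluster: finite-size scaling in percolation}, Comm. Math. Phys. 224 (2001), 153--204.

\bibitem[Cer00]{Cer00} R. Cerf, \emph{Large deviations for three dimensional supercritical percolation}, Ast\'erisque 267 (2000).

\bibitem[CCFS86]{CCFS86} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett. 57 (1986), 2999--3002.

\bibitem[CCN87]{CCN87} J. T. Chayes, L. Chayes and C. M. Newman, \emph{Bernoulli percolation above threshold: an invasion percolation analysis}, Ann. Probab. 15 (1987), 1272--1287.

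\bibitem[CGAG80]{CGAG80} J. P. Clerc, G. Giraud, S. Alexander and E. Guyon, \emph{Conductivity of a mixture of conducting and insulating grains: dimensionality effects}, Phys. Rev. B 22 (1980), 2489--2494.

\bibitem[DP96]{DP96} J.-D. Deuschel and A. Pisztora, \emph{Surface order large deviations for high-density percolation}, Probab. Theory Related Fields 104 (1996), 467--482.

\bibitem[DKT21]{DKT21} H. Duminil-Copin, G. Kozma and V. Tassion, \emph{Upper bounds on the percolation correlation length}, in: In and Out of Equilibrium 3, Progr. Probab. 77, Birkh\"auser, 2021, 347--369.

\bibitem[DST16]{DST16} H. Duminil-Copin, V. Sidoravicius and V. Tassion, \emph{Absence of infinite cluster for critical Bernoulli percolation on slabs}, Comm. Pure Appl. Math. 69 (2016), 1397--1411.

\bibitem[DT16]{DT16} H. Duminil-Copin and V. Tassion, \emph{A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model}, Comm. Math. Phys. 343 (2016), 725--745.

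\bibitem[Fen26]{Fen26} Y. Feng, \emph{Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher}, arXiv:2612.24674.

\bibitem[FB72]{FB72} M. E. Fisher and M. N. Barber, \emph{Scaling theory for finite-size effects in the critical region}, Phys. Rev. Lett. 28 (1972), 1516--1519.

\bibitem[Gri99]{Gri99} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.

\bibitem[GM90]{GM90} G. R. Grimmett and J. M. Marstrand, \emph{The supercritical phase of percolation is well behaved}, Proc. Roy. Soc. London Ser. A 430 (1990), 439--457.

\bibitem[GLZ26]{GLZ26} H. Guo, X. Li and Y. Zeng, \emph{Quasi-multiplicativity and scaling relations in three-dimensional critical percolation}, arXiv:2612.50439.

\bibitem[Kes87]{Kes87} H. Kesten, \emph{Scaling relations for 2D-percolation}, Comm. Math. Phys. 109 (1987), 109--156.

\bibitem[KZ90]{KZ90} H. Kesten and Y. Zhang, \emph{The probability of a large finite cluster in supercritical Bernoulli percolation}, Ann. Probab. 18 (1990), 537--555.

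\bibitem[KN24]{KN24} G. Kozma and S. Nitzan, \emph{A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality}, arXiv:2401.12397.

\bibitem[LSS97]{LSS97} T. M. Liggett, R. H. Schonmann and A. M. Stacey, \emph{Domination by product measures}, Ann. Probab. 25 (1997), 71--95.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Critical bond and site percolation on the cubic lattice}, preprint, September 2026, github.com/openai/math.

\bibitem[Pis96]{Pis96} A. Pisztora, \emph{Surface order large deviations for Ising, Potts and percolation models}, Probab. Theory Related Fields 104 (1996), 427--466.

\bibitem[SL03]{SL03} P. Sotta and D. Long, \emph{The crossover from 2D to 3D percolation: theory and numerical simulations}, Eur. Phys. J. E 11 (2003), 375--388.

\end{thebibliography}

\end{document}
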